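# The Prym moduli space of genus 16 and the level three moduli space of genus 11 are of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $\mathcal R_{16}$ of étale double covers of curves of genus 16 is of general type. This was the only open case in genus at least 13. The proof uses a new divisor, consisting of the pairs $[C,\eta]$ that carry a $\mathfrak g^1_{11}$ whose twist by $\eta$ is effective. We also prove that $\mathcal R_{11,3}$ is of general type, answering a question of Chiodo, Eisenbud, Farkas and Schreyer. Neither proof uses a computer.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal R_{g,\ell}$ be the irreducible moduli space of pairs $[C,\eta]$, where $C$ is a smooth curve of genus $g$ and $\eta\in\operatorname{Pic}^0(C)$ has order $\ell$. Put $\mathcal R_g=\mathcal R_{g,2}$.

### Known results

The space $\mathcal R_g$ is of general type for $g=14$ and $g\ge17$ (Farkas–Ludwig [FL]), for $g=15$ (Bruns [B1]), and for $g=13$ (Farkas–Jensen–Payne [FJP]).

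Genus 16 was included in the statement of [FL], and [B1] takes it as known. However, the argument requires the Prym–Green conjecture in genus 16, and computations indicate that the conjecture is false there [CEFS], [PW]. The case is recorded as open in [FJP, §1.1], is expected to be of general type in [FV], and is still excluded in the 2026 account [CR].

In level three, Chiodo, Eisenbud, Farkas and Schreyer [CEFS] proved that $\mathcal R_{g,3}$ is of general type for $g\ge12$ and that $\kappa(\mathcal R_{11,3})\ge19$. They asked whether equality holds. Bruns [B2] suggested that $\mathcal R_{11,3}$ should be of general type.

### New results

**Theorem A.** *The space $\overline{\mathcal R}_{16}$ is of general type. Together with the results above, $\overline{\mathcal R}_g$ is therefore of general type for every $g\ge13$.*

**Theorem B.** *The space $\overline{\mathcal R}_{11,3}$ is of general type. Its Kodaira dimension is thus 30.*

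### Method

As in [B1], we work with triples $(C,\eta,L)$ and impose a determinantal condition on the sections of $L$ and of $L\otimes\eta$ together. Irreducibility reduces nondegeneracy to one special example, and the Porteous class is then pushed forward to the moduli space.

Bruns uses the finitely many $\mathfrak g^4_{16}$'s on a curve of genus 15 and a multiplication map. We let $L$ vary in the whole Picard variety and impose Brill–Noether conditions on both twists. In genus 16 this gives the locus
$$\{[C,\eta]:\ \exists L\in \operatorname{Pic}^{11}(C)\text{ with } h^0(L)\ge2,\ h^0(L\otimes\eta)\ge1\}.$$
The two conditions have codimensions 12 and 5, whose sum is $g+1$. The analogous locus with one section on each side, in odd genus, is the difference divisor of [FL].

We construct the divisor on the universal compactified Jacobian, with $\eta$ replaced by an arbitrary line bundle of degree 0. There, effectivity follows from a dimension count and the class can be computed on a fixed curve. For Theorem B we also use a rank two version of the construction. It combines the torsion twists of vector bundles used in [B2] with Mukai's description of curves of genus 11.

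## 2. Preliminaries

Divisor classes are taken on moduli stacks, with rational coefficients. A class is *effective* if it is represented by an effective $\mathbb Q$-divisor. In this section $g\ge5$ and $\ell\in\{2,3\}$.

### 2.1. The universal Jacobian

Let $\widetilde{\mathcal M}_g\subset\overline{\mathcal M}_g$ parametrize irreducible curves with at most one node. Let $\mathcal U\supset\widetilde{\mathcal M}_g$ be the smooth Deligne–Mumford stack of integral curves of arithmetic genus $g$ with at most one singular point, which is a node or an ordinary cusp. The cuspidal locus has codimension 2. Hence the classes $\lambda$ and $\delta:=\delta_0$, and Mumford's relation $\kappa_1=12\lambda-\delta$, extend to $\mathcal U$.

Let $\overline{\mathcal J}^d\to\mathcal U$ be the relative compactified Jacobian, parametrizing rank one torsion-free sheaves with $\chi=d+1-g$. Let $\mathcal J^d\subset\overline{\mathcal J}^d$ be the locus of line bundles. The morphism $\overline{\mathcal J}^d\to\mathcal U$ is proper and flat, with integral fibres of dimension $g$ [AIK], [AK1]. Its total space is smooth [FGS].

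On a singular curve with normalization $\nu:Y\to C$, the noninvertible sheaves are the sheaves $\nu_*M$ with $M\in\operatorname{Pic}^{d-1}(Y)$. They form a locus of codimension 2 in $\overline{\mathcal J}^d$.

For a family $\xi$ of such sheaves of degree 0 on $f:\mathcal C\to T$, put
$$\vartheta=\lambda-\tfrac12c_1(Rf_*\xi)-\tfrac12c_1\bigl(Rf_*(\xi\otimes\omega_f)\bigr).$$
The two complexes have opposite ranks. So this expression is unchanged on twisting $\xi$ by a line bundle from $T$, and it defines a class on $\overline{\mathcal J}^0$. For invertible $\xi$, Grothendieck–Riemann–Roch gives $\vartheta=-\frac12f_*(c_1(\xi)^2)$. Thus $\vartheta$ vanishes on the zero section and restricts to the principal polarization $\theta$ on the Jacobian of a smooth curve.

The rational Picard group of the degree 0 universal Jacobian over $\mathcal M_g$ is spanned by $\lambda$ and $\vartheta$ [MV]. Our boundary is irreducible, so
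$$\operatorname{Pic}_{\mathbb Q}(\overline{\mathcal J}^0)=\langle\lambda,\delta,\vartheta\rangle. \tag{1}$$

### 2.2. Level curves

Let $\pi:\overline{\mathcal R}_{g,\ell}\to\overline{\mathcal M}_g$ be the compactification of [FL], [CEFS], and put $\widetilde{\mathcal R}_{g,\ell}=\pi^{-1}(\widetilde{\mathcal M}_g)$. As a map of stacks, $\pi$ ramifies only along a divisor $\Delta_0^{\rm ram}$ over $\Delta_0$, with index $\ell$. Denote its class by $\delta^{\rm ram}$.

The universal root $\mathcal P$ lives on a family $f$ of quasistable curves and has degree 1 on exceptional components. Its direct image on the stable model is a flat family of rank one torsion-free sheaves, and its higher direct image vanishes. This gives a morphism
$$j:\widetilde{\mathcal R}_{g,\ell}\longrightarrow\overline{\mathcal J}^0 .$$
By [FL, Proposition 1.6] and [CEFS, §1], $f_*(c_1(\mathcal P)^2)=-\frac{\ell-1}{\ell}\delta^{\rm ram}$. With the Hurwitz formula, this gives on $\widetilde{\mathcal R}_{g,\ell}$
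$$j^*\vartheta=\frac{\ell-1}{2\ell}\,\delta^{\rm ram},\qquad K=13\lambda-2\delta+(\ell-1)\delta^{\rm ram}=j^*(13\lambda-2\delta+2\ell\vartheta). \tag{2}$$
We usually omit $j^*$.

The next lemma handles the remaining boundary divisors.

**Lemma 1.** *Let $G\equiv a\lambda-\sum b_i\delta_i$ be the closure in $\overline{\mathcal M}_g$ of an effective $\mathbb Q$-divisor on $\mathcal M_g$, with $b_i\ge2$ for all $i\ge2$. Suppose that on $\widetilde{\mathcal R}_{g,\ell}$*
$$K\equiv\epsilon\lambda+F+\pi^*G,$$
*where $\epsilon>0$ and $F$ is an effective $\mathbb Q$-divisor. Then $\overline{\mathcal R}_{g,\ell}$ is of general type.*

*Proof.* Let $\Gamma$ run over the components of the divisors $\pi^{-1}(\Delta_i)$, $1\le i\le g/2$. Then $\pi^*\delta_i$ is the sum of the classes $\delta_\Gamma$ lying over it. Let $\overline F$ be the closure of $F$, and write
$$\overline F+\pi^*G\equiv(13-\epsilon)\lambda-2\pi^*\delta_0+(\ell-1)\delta^{\rm ram}-\sum_\Gamma c_\Gamma\delta_\Gamma .$$
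The left side contains no $\Gamma$ in its support.

Suppose that $\Gamma$ lies over $\Delta_i$ with $i\ge2$. Start from a general point of $\Gamma$ and move the point of attachment along the component of genus $g-i$. On the resulting complete curve, $\delta_\Gamma$ has degree $2-2(g-i)<0$, while $\lambda$ and all other boundary classes have degree 0. Since $\overline F$ has nonnegative degree on this curve, its coefficient of $-\delta_\Gamma$ is nonnegative. Hence $c_\Gamma\ge b_i\ge2$.

Suppose that $\Gamma$ lies over $\Delta_1$. Attach a pencil of plane cubics to a general pointed curve of genus $g-1$. This family has degrees $(\lambda,\delta_0,\delta_1)=(1,12,-1)$. A finite cover of it, of some degree $e$, lifts to a curve through a general point of $\Gamma$. On the lift, $\delta_\Gamma$ has degree $-e$, the other $\delta_{\Gamma'}$ have degree 0, and $\ell\delta^{\rm ram}$ has degree at most $12e$. Therefore
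$$0\le 13-\epsilon-24+12\,\frac{\ell-1}{\ell}+c_\Gamma,$$
and $c_\Gamma\ge3$.

By the Hurwitz formula, the canonical class of the coarse space is the sum of an effective class and
$$\pi^*\Bigl(13\lambda-2\delta_0-3\delta_1-2\sum_{i\ge2}\delta_i\Bigr)+(\ell-1)\delta^{\rm ram}.$$
It is therefore the sum of $\epsilon\lambda$ and an effective class, so it is big. Pluricanonical forms on the smooth locus of the coarse space extend to any resolution, by [FL, Theorem 6.1] for $\ell=2$ and [CF] for $\ell=3$. ∎

## 3. A Brill–Noether theorem for $L$ and $L\otimes\eta$

**Proposition 2.** *Let $\ell\ge2$, $r,s\ge0$ and $d\le g-1$. If a general $[C,\eta]\in\mathcal R_{g,\ell}$ carries a line bundle $L$ of degree $d$ with $h^0(L)\ge r+1$ and $h^0(L\otimes\eta)\ge s+1$, then*
$$(r+1)(g-d+r)+(s+1)(g-d+s)\le g .$$

*Proof.* We adapt the standard argument with limit linear series [EH1] on an elliptic chain. The existence of $L$ is a closed condition and $\mathcal R_{g,\ell}$ is irreducible, so every smooth pair carries such an $L$.

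Take elliptic curves $E_1,\dots,E_g$ with points $p_i,q_i$ such that $p_i-q_i$ is not torsion, and glue $q_i$ to $p_{i+1}$. Choose a line bundle on the chain whose restriction $\eta_i$ to every $E_i$ has order $\ell$. It extends to a line bundle $\eta$ of order $\ell$ on a smoothing over $\mathbb C[[t]]$.

After a finite base change, the generic fibre carries $L$. Resolving the total space inserts chains of rational curves at the nodes. We obtain a limit $\mathfrak g^r_d$ from $L$ and a limit $\mathfrak g^s_d$ from $L\otimes\eta$. Since $\eta$ has degree 0 on every component, their $E_i$-aspects have underlying line bundles $L_i$ and $L_i\otimes\eta_i$.

Let $a^i_0<\dots<a^i_r$ and $b^i_0>\dots>b^i_r$ be the vanishing orders of the first series at $p_i$ and $q_i$. For each $k$, a dimension count gives a nonzero section vanishing on $a^i_kp_i+b^i_kq_i$. Thus $a^i_k+b^i_k\le d$, and equality implies
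$$L_i\cong\mathcal O_{E_i}\bigl(a^i_kp_i+(d-a^i_k)q_i\bigr). \tag{3}$$
The compatibility condition gives $a^{i+1}_k\ge d-b^i_k$. This also holds across the inserted chains, since $a_k+b_k\le d$ on each rational component.

Put $a^{g+1}_k=d-b^g_k$. Then
$$k\le a^1_k\le a^2_k\le\dots\le a^{g+1}_k\le d-r+k .$$
So for each $k$, at least $g-d+r$ of the $g$ steps are equalities, and (3) holds at each of those steps. As $p_i-q_i$ is not torsion, a given $i$ satisfies (3) for at most one $k$. Hence $L_i$ has the form $\mathcal O(ap_i+(d-a)q_i)$ for at least $(r+1)(g-d+r)$ indices $i$.

Likewise, $L_i\otimes\eta_i$ has this form for at least $(s+1)(g-d+s)$ indices. No index occurs in both sets. Otherwise $\eta_i\cong\mathcal O(m(p_i-q_i))$ for some integer $m$, which is impossible for a nontrivial torsion bundle. ∎

## 4. Two divisors on the universal Jacobian

In this section
$$(g,r,d)=(16,1,11)\quad\text{or}\quad(11,0,5).$$
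The Brill–Noether number $\rho=g-(r+1)(g-d+r)$ is 4 or 5 respectively. In both cases $\rho+d=g-1$.

**Theorem 3.** *There is an effective divisor $D_g$ on $\overline{\mathcal J}^0$ whose support over each smooth curve $C$ is contained in $W^0_d(C)-W^r_d(C)$, with class*
$$[D_{16}]=1716\,(276\lambda-43\delta+105\vartheta),\qquad [D_{11}]=14\,(32\lambda-5\delta+18\vartheta).$$

### 4.1. Construction

For $s\in\{0,r\}$, let $\mathcal W^s\subset\overline{\mathcal J}^d$ be the determinantal locus where $h^0\ge s+1$.

**Lemma 4.** *The locus $\mathcal W^s$ has the expected codimension $(s+1)(g-d+s)$.*

*Proof.* We need only bound its dimension from above. In a fibre of $\mathcal W^0\to\mathcal U$, the noninvertible sheaves are parametrized by $W^0_{d-1}(Y)$. The invertible ones come from effective Cartier divisors of degree $d$, which form a family of dimension $d$ [AIK]. This settles $s=0$.

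For $(g,s,d)=(16,1,11)$ we must show that $\dim\mathcal W^1\le49$. Pairs consisting of a smooth curve of genus $h$ and a $\mathfrak g^1_e$, with base points allowed, form a space of dimension $2h+2e-5$ [ACG, Chapter XXI]. So the part over smooth curves has dimension 49.

A singular curve is determined by its normalization $Y$, of genus 15, and the conductor $Z\subset Y$, a divisor of degree 2. The noninvertible sheaves come from $\mathfrak g^1_{10}$'s on $Y$ and contribute dimension at most $45+2$.

An invertible $L$ with a pencil $V$ gives a $\mathfrak g^1_{11}$ on $Y$, and these depend on 47 parameters. The sheaf $L$ is recovered from $\nu^*L$ and a line in $H^0(\nu^*L|_Z)$ containing the image of $V$. If this image is nonzero, the line is determined, and the choice of $Z$ adds at most two parameters. If it is zero, then $Z$ lies in the base locus of $V$. There are then finitely many choices of $Z$, and the line adds one parameter. ∎

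On the smooth stack $X=\mathcal J^0\times_{\mathcal U}\overline{\mathcal J}^d$, consider the smooth morphisms
$$\mathrm{pr}_2(\xi,L)=L,\qquad m(\xi,L)=L\otimes\xi .$$
The loci $\mathrm{pr}_2^{-1}\mathcal W^r$ and $m^{-1}\mathcal W^0$ have codimensions adding up to $g+1$, and $\dim X=5g-3$.

Their intersection maps to $\mathcal W^r$ with fibres of dimension at most $d$. This is clear over an invertible $L$. Over $L=\nu_*M$ the fibre is $\{\xi:M\otimes\nu^*\xi\in W^0_{d-1}(Y)\}$, which has dimension $(d-1)+1$. So the intersection has dimension at most
$$3g-3+\rho+d=4g-4 .$$
The two loci therefore meet properly, and their intersection product is an effective cycle. Since $\mathrm{pr}_1$ is proper,
$$\mathrm{pr}_{1*}\bigl(\mathrm{pr}_2^*[\mathcal W^r]\cdot m^*[\mathcal W^0]\bigr)$$
is an effective divisor on $\mathcal J^0$. Let $D_g$ be its closure in $\overline{\mathcal J}^0$. It has the stated support, and by (1) we can write
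$$[D_g]=a\lambda-b\delta+n\vartheta .$$

As $\mathrm{pr}_1$ is also flat, this pushforward class commutes with pullback to any smooth variety mapping to $\mathcal J^0$. We apply this to a fibre and to two curves in the zero section.

### 4.2. The coefficient $n$

On the Jacobian of a smooth curve, $n\theta$ is the pushforward of $[W^r_d]\times[W^0_d]$ under the difference map. Put $w_i=[W^0_i]=\theta^{g-i}/(g-i)!$. Addition of divisors shows that the sum map sends $w_i\times w_k$ to $\binom{i+k}{i}w_{i+k}$. The difference map does the same, because $-1$ acts trivially on even cohomology.

In genus 16 we have $[W^1_{11}]=\theta^{12}/(6!\,7!)=132\,w_4$. Therefore
$$n=132\binom{15}{4}=180180\quad(g=16),\qquad n=\binom{10}{5}=252\quad(g=11). \tag{4}$$

### 4.3. The coefficients $a$ and $b$

For a smooth complete curve $T\to\mathcal U$, pulling back along the zero section gives
$$\deg_T(a\lambda-b\delta)=\int_{\overline{\mathcal J}^d\times_{\mathcal U}T}[\mathcal W^r]\cdot[\mathcal W^0]. \tag{5}$$
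By Lemma 4, the Thom–Porteous formula computes these classes. (It applies on the stack of sheaves, a $\mathbb G_m$-gerbe over $\overline{\mathcal J}^d$, which carries a universal sheaf.) Thus for any family $\mathcal L$ of sheaves, with $c_i=c_i(-Rf_*\mathcal L)$, the integrand pulls back to
$$\Phi=c_5\,(c_6^2-c_5c_7)\quad(g=16),\qquad \Phi=c_6^2\quad(g=11).$$

**Two test curves.** Fix a smooth curve $Y$ of genus $h=g-1$ and a point $y\in Y$. Put $T=Y$, and let $\Delta\subset Y\times T$ be the diagonal. Let $\mathcal Z$ be one of the divisors
$$\mathcal Z_0=\Delta+(\{y\}\times T),\qquad\mathcal Z_1=2\Delta .$$
Pinching $Y\times T$ along $\mathcal Z\to T$ gives a flat family $f:\mathcal C\to T$ of curves with one node or cusp. There is an exact sequence
$$0\to\mathcal O_{\mathcal C}\to\nu_*\mathcal O_{Y\times T}\to\mathcal O_{\mathcal Z}/\mathcal O_T\to0 .$$
The last term is $\mathcal O_T(-y)$ for $\mathcal Z_0$ and $\omega_T$ for $\mathcal Z_1$. Hence $\deg\lambda$ is $1$ or $2-2h$.

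Also $\nu^*\omega_f=\omega_Y(\mathcal Z)$, whose self-intersection $\deg\kappa_1$ is $2h$ or $0$. Calling the two families $T_0$ and $T_1$, we get
$$\deg_{T_0}(\lambda,\delta)=(1,\ 12-2h),\qquad \deg_{T_1}(\lambda,\delta)=(2-2h)\,(1,\ 12). \tag{6}$$

**Their compactified Jacobians.** We use the presentation construction of [AK2]. Let $\mathcal M$ be the Poincaré bundle on $Y\times\operatorname{Pic}^d(Y)$, trivial along $\{y\}\times\operatorname{Pic}^d(Y)$. Let $x$ be the class of a point of $Y$, and let $\theta$ now denote the theta class of $Y$. In cohomology [ACGH, Chapters VII–VIII],
$$c_1(\mathcal M)=dx+\gamma,\qquad x^2=x\gamma=0,\qquad\gamma^2=-2x\theta,\qquad c(-R\mathrm{pr}_*\mathcal M)=e^\theta .$$

Let $\mathcal V$ be the rank two bundle on $T\times\operatorname{Pic}^d(Y)$ with fibre $H^0(M|_{\mathcal Z_t})$ at $(t,M)$. Let $P$ be its bundle of rank one quotients, and put $\zeta=c_1(\mathcal O_P(1))$. The sheaf
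$$\mathcal L=\ker\bigl(\nu_*\mathcal M\to\mathcal V\to\mathcal O_P(1)\bigr),$$
with the last two terms supported at the singular point, is a flat family of rank one torsion-free sheaves with $\chi=d+1-g$.

Each line bundle $L$ on $\mathcal C_t$ occurs exactly once in this family, with $M=\nu^*L$. So $P\to\overline{\mathcal J}^d\times_{\mathcal U}T$ is birational, and (5) equals $\int_P\Phi$. The defining sequence of $\mathcal L$ gives $c(-Rf_*\mathcal L)=e^\theta(1+\zeta)$, that is,
$$c_i=\frac{\theta^{i-1}(\theta+i\zeta)}{i!}. \tag{7}$$

The natural filtration of $\mathcal M|_{\mathcal Z}$ gives the Chern roots of $\mathcal V$. The pushforward of $\zeta^{k+1}$ to $T\times\operatorname{Pic}^d(Y)$ is their $k$-th complete symmetric polynomial:

| | Chern roots of $\mathcal V$ | pushforward of $\zeta^2$ | pushforward of $\zeta^3$ |
|---|---|---|---|
| $T_0$ | $0,\ \ (d-1)x+\gamma$ | $(d-1)x+\gamma$ | $-2x\theta$ |
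| $T_1$ | $dx+\gamma,\ \ (d+2h-2)x+\gamma$ | $(2d+2h-2)x+2\gamma$ | $-6x\theta$ |

Higher powers of $\zeta$ push forward to zero. Moreover $\theta^{h+1}=\gamma\theta^h=0$ and $\int x\theta^h=h!$. Writing $\Phi=\sum_k\Phi_k\theta^{h+2-k}\zeta^k$, we obtain
$$\int_P\Phi=\begin{cases}h!\,\bigl[(d-1)\Phi_2-2\Phi_3\bigr]&\text{for }T_0,\\[2pt] h!\,\bigl[(2d+2h-2)\Phi_2-6\Phi_3\bigr]&\text{for }T_1.\end{cases} \tag{8}$$

**Genus 16.** By (7),
$$c_6^2-c_5c_7=\frac{\theta^{10}}{6!\,7!}\bigl[7(\theta+6\zeta)^2-6(\theta+5\zeta)(\theta+7\zeta)\bigr]=\frac{\theta^{10}}{6!\,7!}(\theta^2+12\theta\zeta+42\zeta^2).$$
Multiplying by $c_5$ gives
$$\Phi=\frac{\theta^{14}}{5!\,6!\,7!}\,(\theta^3+17\theta^2\zeta+102\,\theta\zeta^2+210\,\zeta^3).$$
Since $15!/(5!\,6!\,7!)=3003$, equations (5), (6) and (8) become
$$a+18b=3003\,(10\cdot102-2\cdot210)=3003\cdot600,$$
$$28\,(12b-a)=3003\,(50\cdot102-6\cdot210)=3003\cdot3840 .$$
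The solution is $a=1716\cdot276$ and $b=1716\cdot43$. By (4), $n=1716\cdot105$.

**Genus 11.** Here $\Phi=\theta^{10}(\theta+6\zeta)^2/(6!)^2$, so $10!\,\Phi_2=252$ and $\Phi_3=0$. The equations are
$$a+8b=4\cdot252,\qquad 18\,(12b-a)=28\cdot252 .$$
Thus $a=448$ and $b=70$. This proves Theorem 3. ∎

**Corollary 5.** *The class $276\lambda-43\delta+105\vartheta$ is effective on $\widetilde{\mathcal R}_{16}$. The class $32\lambda-5\delta+18\vartheta$ is effective on $\widetilde{\mathcal R}_{11,3}$.*

*Proof.* The divisor $D_g$ is Cartier, since $\overline{\mathcal J}^0$ is smooth. As $12+5>16$ and $6+6>11$, Proposition 2 shows that the general point of the image of $j$ lies outside $D_g$. Hence $j^*D_g$ is an effective divisor. ∎

*Remark.* The genus 11 class agrees with the class of the difference divisor computed by syzygy methods in [FL] and [CEFS]. The same calculation for $(g,r,d)=(4,1,3)$ gives $16\lambda-2\delta+2\vartheta$, which is the class of $\mathcal D_{4:3}$ in [FL]. These are independent checks on (4)–(8).

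## 5. Proof of Theorem A

By [EH2, Theorem 2], the closure of the Petri divisor of pencils of degree 9 in $\mathcal M_{16}$ has slope $489/72=163/24$. Rescale it to
$$E\equiv\tfrac{163}{24}\lambda-\delta_0-\sum_{i=1}^8b_i\delta_i .$$
For the closure $a\lambda-\sum b_i\delta_i$ of any effective divisor on $\mathcal M_g$, one has $b_i\ge(6i+18)b_0-(i+1)a$ when $2\le i\le9$ [FP, Theorem 1.1(a)]. For $E$ this gives
$$b_i\ge\frac{269-19i}{24}\ge\frac{39}{8}\qquad(2\le i\le8).$$

On $\widetilde{\mathcal R}_{16}$, formula (2) gives $\delta^{\rm ram}=4\vartheta$ and $K=13\lambda-2\delta+4\vartheta$. Comparing coefficients,
$$109\,K=\tfrac7{12}\lambda+4\,(276\lambda-43\delta+105\vartheta)+4\,\delta^{\rm ram}+46\left(\tfrac{163}{24}\lambda-\delta\right).$$
The second term is effective by Corollary 5, and the third is a boundary divisor. Since $\frac{46}{109}\cdot\frac{39}{8}=\frac{897}{436}>2$, Lemma 1 applies with $G=\frac{46}{109}E$ and $\epsilon=\frac7{1308}$. ∎

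## 6. Proof of Theorem B

Let $g=11$ and $\ell=3$. By [EH2, Theorem 1], the closure of the hexagonal locus is a positive multiple of
$$7\lambda-\delta_0-5\delta_1-9\delta_2-12\delta_3-14\delta_4-15\delta_5. \tag{9}$$
Put $B=7\lambda-\delta$. By (2) and Corollary 5, on $\widetilde{\mathcal R}_{11,3}$ we have
$$K=6\vartheta-\lambda+2B,\qquad\text{and}\qquad U:=9\vartheta-\tfrac32\lambda+\tfrac52B\ \text{ is effective}.$$
The identity $K=\frac23U+\frac13B$ is the source of the bound $\kappa\ge19$ in [CEFS]. To prove bigness we need one more divisor.

**Proposition 6.** *For some $\beta\in\mathbb Q$, the class $\Xi=2\vartheta-\frac7{12}\lambda+\beta B$ is effective on $\widetilde{\mathcal R}_{11,3}$.*

*Proof.* **Step 1: K3 surfaces.** Let $\mathcal F$ be a smooth dense open subvariety of the moduli space of primitively polarized K3 surfaces $(S,H)$ with $H^2=20$. We take it small enough to carry a universal surface with $H$ very ample, and shrink it further when needed. Let $\Omega\to\mathcal F$ parametrize the irreducible curves $C\in|H|$ with at most one node. Mukai [M2] proved that $\mu:\Omega\to\widetilde{\mathcal M}_{11}$ is birational.

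A Lefschetz pencil $R\subset|H|$ on a very general $S$ is a complete curve in $\Omega$, with $\lambda\cdot R=12$ and $\delta\cdot R=84$ [FP, Lemma 2.1]. The fibres of $\Omega\to\mathcal F$ are open in $\mathbb P^{11}$, so
$$K_\Omega\cdot R=-12=(13\lambda-2\delta)\cdot R .$$
Thus the ramification divisor of $\mu$ has degree 0 on $R$, and it cannot dominate $\mathcal F$. After shrinking $\mathcal F$, the map $\mu$ is étale and birational, hence an open immersion.

**Step 2: rank two bundles.** Suppose that $\operatorname{Pic}(S)=\mathbb ZH$. By [M1], the moduli space $\widehat S$ of stable sheaves with the primitive isotropic Mukai vector $(2,H,5)$ is a K3 surface. Each $E\in\widehat S$ is slope stable. It is also locally free, since otherwise its double dual would be stable with Mukai square less than $-2$. We have
$$c_2(E)=7,\qquad E^\vee\cong E(-H),\qquad\chi(E)=\chi(E(-H))=7,\qquad H^0(E(-H))=0 .$$
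In particular $h^0(E|_C)\ge h^0(E)\ge7$ for every $C\in|H|$.

For smooth $C$, the bundle $E|_C$ has degree 20 and $\chi=0$. We claim that it is semistable. Suppose it has a quotient line bundle $A$ with $\deg A\le9$. Then $E'=\ker(E\to A)$ is a vector bundle on $S$ with trivial determinant and $c_2(E')=\deg A-13<0$. It is self-dual and $\chi(E')=4-c_2(E')>0$, so it has a nonzero section. This section cannot vanish on a curve, because $H^0(E(-H))=0$. Hence $c_2(E')\ge0$, a contradiction.

By Raynaud's theorem for semistable bundles of rank two [R],
$$\Theta_E=\{\xi\in\operatorname{Pic}^0(C):H^0(E|_C\otimes\xi)\neq0\}$$
is the support of a divisor of class $2\theta$. It contains the origin.

**Step 3: one good torsion point.** We claim that on a general Jacobian, no effective divisor of class $2\theta$ contains all the 3-torsion points. The line bundles of class $2\theta$ form a proper family, so this property is open in families of principally polarized abelian varieties. It suffices to check it on a product $\prod E_i$ of elliptic curves, which is the Jacobian of a curve of compact type.

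There, every such line bundle is an exterior product of line bundles $N_i$ of degree 2. Restriction of sections of $N_i$ to the nine points of $E_i[3]$ is injective. The tensor product of these maps is injective as well, which proves the claim.

Since $0\in\Theta_E$, it follows that for very general $(S,C)$ and any $E\in\widehat S$, some $\eta$ of order 3 satisfies
$$H^0(E|_C\otimes\eta)=0. \tag{10}$$

**Step 4: all torsion points.** Shrink $\mathcal F$ so that the relative moduli space $\widehat{\mathcal S}\to\mathcal F$ is smooth with irreducible fibres and parametrizes only vector bundles. By Step 1, the space of quadruples $(S,C,\eta,E)$ with $C$ smooth maps smoothly, with irreducible fibres, onto an open subset of $\mathcal R_{11,3}$. So it is irreducible, and (10) holds at its general point. Forgetting $\eta$ is a finite map. Hence for general $(S,C,E)$, the vanishing (10) holds for every $\eta$ of order 3.

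Choose a local étale multisection of $\widehat{\mathcal S}\to\mathcal F$ through such a pair $(S,E)$, over which a universal bundle exists. After shrinking $\mathcal F$, we obtain a connected finite étale cover $\mathcal F'\to\mathcal F$, of some degree $e$, with a family of bundles $E$. At the general point of the irreducible variety $\Omega'=\Omega\times_{\mathcal F}\mathcal F'$, the vanishing (10) holds for every $\eta$ of order 3.

**Step 5: the divisor.** On $\mathcal J^0\times_{\mathcal U}\Omega'$, the condition $H^0(E|_C\otimes\xi)\ne0$ defines an effective divisor of class $-c_1\bigl(Rf_*(E|_C\otimes\xi)\bigr)$. Push it forward to $\mathcal J^0|_\Omega$, and let $D$ be its closure in $\overline{\mathcal J}^0$. By Step 4, $j^*D$ is an effective divisor. By (1) and Step 2,
$$[D]=a\lambda-b\delta+2e\,\vartheta$$
for some $a,b\in\mathbb Q$.

Restrict this class to the zero section over a pencil $R\subset\Omega$. The preimage of $R$ in $\Omega'$ consists of $e$ copies of $R$. For each copy, the total space $\mathcal C\subset S\times R$ of the pencil gives an exact sequence
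$$0\to E(-H)\boxtimes\mathcal O_R(-1)\to E\boxtimes\mathcal O_R\to E|_{\mathcal C}\to0 .$$
Therefore $\deg Rf_*(E|_{\mathcal C})=\chi(E(-H))=7$. This gives $12a-84b=-7e$, that is,
$$[D]=e\left(2\vartheta-\tfrac7{12}\lambda\right)+bB .$$
Take $\beta=b/e$. ∎

To finish the proof of Theorem B, observe that for every rational $t$,
$$K=\frac t4\,\lambda+\Bigl(\frac23-\frac{2t}9\Bigr)U+t\,\Xi+\Bigl(\frac13+\frac{5t}9-t\beta\Bigr)B .$$
For small $t>0$, the two middle terms are effective and the coefficient of $B$ exceeds $2/9$. In (9), the coefficients of $-\delta_i$ for $i\ge2$ are at least 9. So Lemma 1 applies, with $G$ the corresponding multiple of the hexagonal divisor. ∎
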